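\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\bC{{\mathbb C}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\cO{{\mathcal O}}
\def\cK{{\mathcal K}}
\def\cT{{\mathcal T}}
\def\tY{{\widetilde Y}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{\mathcal{H}\mathit{om}}
\DeclareMathOperator{\End}{End}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[On the logarithmic Lang--Vojta locus]{On the logarithmic Lang--Vojta locus of a very general hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\small{\bf Abstract.} Let $X\subset\bP^n$ be a very general hypersurface of degree $d\geq n+2$, which is the whole range in which $(\bP^n,X)$ is of log-general type. For $n$ larger than an absolute constant, we prove that a subvariety fails to be of log-general type if and only if it is swept out by rational normal curves meeting $X$ in at most two points. We also prove that $(\bP^n,X)$ is algebraically hyperbolic outside the locus of these curves. Finally, for $n\geq n_0(\varepsilon)$, we replace the coefficient $d-2n$ in the inequality of Chen and Pacienza--Rousseau by $d-n-1-\varepsilon$ for all rational and elliptic curves of degree greater than $3n/(2\varepsilon)$.}
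\end{quote}

\section{Introduction}

Let $X\subset\bP^n$ be a smooth complex hypersurface of degree $d$, and let $Y\not\subset X$ be an irreducible subvariety of dimension $k\geq1$. Choose a resolution $\nu:\tY\to Y$ on which the reduced divisor $D=\nu^{-1}(X)$ has simple normal crossings, and set $\overline K_{\tY}=K_{\tY}+D$. One says that $Y$ is of {\it log-general type} if $\overline K_{\tY}$ is big. For a curve $C$ the degree of this divisor is
$$\chi(C)=2g(\widetilde C)-2+i(C,X),\qquad i(C,X)=\#\,\nu^{-1}(X).$$
The space $\bP^n$ itself is of log-general type exactly when $d\geq n+2$. The conjectures of Lang and Vojta then predict the following.

\begin{conjecture}\label{conj}
If $d\geq n+2$, there are a proper closed subset $Z\subset\bP^n$ and a constant $c>0$ such that every subvariety not contained in $X\cup Z$ is of log-general type, and every curve $C$ not contained in $X\cup Z$ satisfies $\chi(C)\geq c\deg C$.
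\end{conjecture}

For very general $X$, Pacienza and Rousseau \cite{PR} proved that
\begin{equation}\label{PR}
h^0\bigl(\tY,\overline K_{\tY}\otimes\nu^*\cO_{\bP^n}(2n+1-k-d)\bigr)\neq0 .
\end{equation}
Hence $Y$ is of log-general type if $d\geq 2n+2-k$. For curves one obtains the inequality
\begin{equation}\label{Chen}
\chi(C)\geq(d-2n)\deg C,
\end{equation}
first proved by Chen \cite{Ch}. So $Z$ can be taken empty for $d\geq 2n+1$. For $d\leq 2n$ there are lines meeting $X$ in two points, and the problem is to find all the exceptions.

Chen, Riedl and Yeong \cite{CRY} proved the assertion of Conjecture \ref{conj} on curves for very general $X$ of degree $2n$, and determined $Z$ for plane quartics. Abe \cite{Ab2} has studied the version over function fields. In the compact case, the method of Clemens, Ein and Voisin \cite{Cl,E,V} shows that lines account for the exceptional locus down to a degree of about $3n/2$; see \cite{ClR,P,RY,CR}, and also \cite{Ab1}. Proofs of the conjectures of Lang and Vojta for arbitrary varieties have recently been announced, by Alp\"oge with a collaborator and by OpenAI. As reported in \cite{CFT,GHX2}, they provide an exceptional set without describing it. We do not use them.

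Here we describe the exceptions in the whole range $d\geq n+2$, for $n$ large. We call {\it bicontact curve} a rational normal curve (of degree $m\geq1$, spanning a $\bP^m$) which meets $X$ in at most two points. We say that $Y$ is {\it swept out} by such curves if those contained in $Y$ have Zariski dense union in $Y$. Let $Z(X)$ be the closure of the union of all bicontact curves.

\begin{theorem}\label{t1}
There is an integer $n_0$ with the following property. Let $n\geq n_0$, let $X\subset\bP^n$ be a very general hypersurface of degree $d\geq n+2$, and let $Y\not\subset X$ be a subvariety of dimension $k\geq 1$. Then $Y$ is not of log-general type if and only if it is swept out by bicontact curves. In that case it is swept out by bicontact curves of some degree
$$m\leq\frac{n-k}{d-n-1}.$$
\end{theorem}

The condition $d\geq 2n+2-k$ of \cite{PR} says precisely that this bound is less than $1$. The condition $d\geq n+2$ is the weakest one under which the exceptions can lie in a proper closed subset. Bicontact curves of degree $m$ exist if and only if $m(d-n-1)\leq n-1$ (Lemma \ref{count} and Example \ref{example}).

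\begin{corollary}\label{cor}
Under the same assumptions, the Zariski closure of the union of the subvarieties $Y\not\subset X$ which are not of log-general type is $Z(X)$, and $\dim Z(X)\leq 2n+1-d$. The closure of the image of any non-constant morphism $\bC^*\to\bP^n\setminus X$ is a rational normal curve. It is a line if $d>(3n+1)/2$.
\end{corollary}

The same locus works for the second assertion of Conjecture \ref{conj}.

\begin{theorem}\label{t2}
Let $n\geq n_0$ and let $X$ be very general of degree $d\geq n+2$. There is a constant $c>0$ such that $\chi(C)\geq c\deg C$ for every curve $C$ not contained in $X\cup Z(X)$.
\end{theorem}

For rational and elliptic curves we improve \eqref{Chen} in every degree $d\geq n+2$. We reach the coefficient predicted by Vojta, with an explicit bound on the degree of the exceptions.

\begin{theorem}\label{t3}
For every $\varepsilon>0$ there is an integer $n_0(\varepsilon)$ with the following property. If $n\geq n_0(\varepsilon)$ and $X$ is very general of degree $d\geq n+2$, then
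$$2g(\widetilde C)-2+i(C,X)>(d-n-1-\varepsilon)\deg C$$
for every curve $C\not\subset X$ with $g(\widetilde C)\leq1$ and $\deg C>3n/(2\varepsilon)$.
\end{theorem}

We have not computed $n_0$. By \eqref{PR} and \eqref{Chen}, Theorems \ref{t1} and \ref{t2} leave out only the finitely many pairs $(n,d)$ with $n<n_0$ and $n+2\leq d\leq 2n$, and our method does not reach these. Note also that Theorem \ref{t1} produces pluricanonical forms. Unlike \eqref{PR}, it makes no claim on the sections of $\overline K_{\tY}$ itself.

The proofs start, as in \cite{V,PR,CRY}, from the fact that the logarithmic normal sheaf of $Y$ is a quotient of the bundle $M_d$ of forms of degree $d$ vanishing at a point. If this sheaf is negative, the Harder--Narasimhan filtration of $M_e$, for a bounded $e$, attaches to each point of $Y$ a large space of equations of degree $e$. We show that this space is constant along $Y$. The Hilbert function of $Y$ is then so small that $Y$ must be a curve of low degree.

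Several ideas come from earlier work. Lifting $Y$ to a Grassmannian and running the variational argument again is due, in the case of lines, to Voisin \cite{V} and Clemens--Ran \cite{ClR}. The instability of $M_1$ is exploited in \cite{CRY}. Guo, Hou and Xie \cite{GHX1} compare upper and lower bounds for the height of a moving space of functionals containing the evaluation at a point, as we do in \S3.

Section 2 collects the tools and Section 3 proves the main estimate. Theorems \ref{t1} and \ref{t3} are deduced in Section 4, and Theorem \ref{t2} in Section 5.

\section{Preliminaries}

Write $V=\bC^{n+1}$ and $S_j=\mathrm{Sym}^jV^*$, and view $\bP^n$ as the space of lines in $V$. From now on $d\geq n+2$. We call $X$ {\it very general} if it has an equation $F\in S_d$ whose coefficients are algebraically independent over $\bQ$.

\subsection{Fibrations of log-manifolds}
We use the following form of weak positivity; see \cite[Theorem 2.11]{CP1} and \cite[\S3]{CP2}.

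\begin{theorem}[Campana--P\u aun]\label{CP}
Let $W$ be a projective manifold with a simple normal crossing divisor $D$. Let $\pi:W\to B$ be a surjective morphism with connected fibers onto a projective manifold, and let $\mathcal F$ be the kernel of $T_W(-\log D)\to\pi^*T_B$. If $K_W+D$ is pseudo-effective on the very general fiber of $\pi$, then $-c_1(\mathcal F)$ is pseudo-effective.
\end{theorem}

\subsection{Slopes}
Let $H=\nu^*\cO_{\bP^n}(1)$. Let $\alpha\neq0$ be a {\it movable class} on $\tY$, that is, a real curve class which is non-negative on effective divisors. It is positive on big divisors, and we normalize it by $H\cdot\alpha=1$. For a coherent sheaf $E$ put $\deg E=c_1(E)\cdot\alpha$. Torsion sheaves have non-negative degree. Subsets of codimension two do not affect degrees, and we ignore them throughout.

Torsion-free sheaves have Harder--Narasimhan filtrations with respect to $\alpha$, and tensor products of semistable sheaves are semistable \cite{GKP}. We say that a coherent sheaf {\it has slopes $\geq\lambda$} if every quotient $G$ of it satisfies $\deg G\geq\lambda\rk G$. This property passes to quotients, and the bounds add under tensor products. Globally generated sheaves have slopes $\geq0$.

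Let $I$ be a subsheaf of a trivial bundle, $h=-\deg I$, and $B$ a torsion-free sheaf. Then
\begin{equation}\label{hom}
\deg G\leq\mu_{\max}(B)\rk G+h\rk B\qquad\text{for every }G\subset\Hom(I,B).
\end{equation}
To see this, filter $I^*\otimes B$ by the Harder--Narasimhan filtration of $I^*$, whose graded pieces have non-negative degrees adding up to $h$.

On $\tY$ we write $S_j$ also for the trivial bundle $S_j\otimes\cO$, and we set
$$M_j=\ker(S_j\to H^j),\qquad \mu=-\mu_{\min}(M_1).$$
The slopes of $M_1$ are non-positive and its degree is $-1$, so $0<\mu\leq1$. Since $M_j$ is a quotient of $M_1\otimes S_{j-1}$, it has slopes $\geq-\mu$. If $Y$ spans a $\bP^r$, then $M_1$ has a quotient of rank $r$ and degree $-1$. Hence
\begin{equation}\label{span}
\mu\geq1/r .
\end{equation}

\subsection{Hilbert functions}
Let $h_\Gamma$ denote the Hilbert function of a subvariety $\Gamma$. For an irreducible curve of degree $m$ spanning a $\bP^r$, Castelnuovo's estimate \cite[Ch.~III]{ACGH} reads
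\begin{equation}\label{cast}
h_\Gamma(e)\geq1+\sum_{j=1}^e\min\{m,\ j(r-1)+1\}.
\end{equation}

\begin{lemma}\label{hilb}
Let $a\geq1$ be an integer and $e=50a$. Let $\Gamma$ be an irreducible variety spanning a $\bP^r$, with $r\geq 1$. Suppose that $h_\Gamma(e)\leq1+(e+1)b$ for a real number $b$ with $1\leq b\leq ar$. Then $\Gamma$ is a curve of degree at most $1.1\,b$.
\end{lemma}

\begin{proof}
We may assume $r\geq2$. If $\dim\Gamma\geq2$, a general hyperplane section is irreducible, has positive dimension and spans a $\bP^{r-1}$. Its Hilbert function in degree $j$ is therefore at least $j(r-1)+1$. Summing over $j$ gives $h_\Gamma(e)>1+re(e+1)/4$, which is too large.

So $\Gamma$ is a curve. If its degree exceeded $1.1\,b$, the terms of \eqref{cast} with $j\geq3a$ would give
$$h_\Gamma(e)\geq1+1.1\,(47a+1)\,b>1+(e+1)b.\qedhere$$
\end{proof}

\section{Equations of small height}

A saturated subsheaf $I\subset M_e$ is the same as a rational map $\psi$ from $\tY$ to a Grassmannian of $S_e$, sending a point to a space of forms vanishing there. The number $-\deg I$ is the {\it height} of this map. The goal of this section is the following result.

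\begin{proposition}\label{key}
For every $\varepsilon>0$ there is an integer $n_0(\varepsilon)$ such that the following holds for $n\geq n_0(\varepsilon)$ and $X$ very general. Let $\alpha$ be a normalized movable class on $\tY$ and let $0\leq\tau\leq1$. Assume that
\begin{enumerate}
\item[(i)] $\overline K_{\tY}\cdot\alpha\leq d-n-1-\varepsilon$;
\item[(ii)] $\deg d\psi(T_{\tY})\geq-\tau$ for every rational map $\psi$ from $\tY$ to a projective manifold.
\end{enumerate}
Then there are an integer $a$ with $4\leq a\leq\sqrt n$ and a saturated subsheaf $I\subset M_e$, where $e=50a$, such that
$$-\deg I\leq\tau,\qquad \rk(S_e/I)\leq1+(e+1)\min\Bigl\{\frac a\mu,\ \frac{4n}{3\varepsilon}\Bigr\}.$$
\end{proposition}

\subsection{Moving the hypersurface}
The genericity of $X$ enters the proof only through the next lemma.

\begin{lemma}\label{var}
Let $e\geq1$ and let $I\subset M_e$ be saturated, with associated map $\psi$. Put $A=S_e/I$ and $Q=M_e/I$. There are subsheaves
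$$T'\subset T\subset M_d,\qquad T'\subset T''\subset S_d,\qquad\cK\subset\Hom(I,A),$$
and an integer $t\geq0$ with $\binom{t+e}{e}\leq\rk A$, such that:
\begin{enumerate}
\item[(a)] $S_d/T$ is a quotient of $V\otimes H$, and $N=M_d/T$ has rank $n-k$ and degree $\overline K_{\tY}\cdot\alpha-(d-n-1)$;
\item[(b)] $T/T'$ is a subsheaf of $\Hom(I,Q)$ of degree at most $\deg\cK+t-n$, and it is all of $\Hom(I,Q)$ if $e=1$;
\item[(c)] $\rk(T''/T')\leq t+1$ and $S_d/T''\simeq\cK/d\psi(T_{\tY})$;
\item[(d)] the image of $\cK$ in $\Hom(I,H^e)$ has rank at most $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The data $(F,\tY,D,\nu,\psi)$ are defined over a finitely generated field. They are therefore the fiber of a family over a smooth $\overline\bQ$-variety $B_1$, at a point $b$ which lies on no proper $\overline\bQ$-subvariety. As $X$ is very general, the map $B_1\to S_d$ given by the equation is a submersion at $b$. As $X$ is smooth of degree at least $3$, the stabilizer of $F$ in $GL(V)$ is finite.

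Let $B_0$ be the fiber through $b$ of a $\overline\bQ$-morphism from a neighborhood of $b$ to an affine space, chosen so that $T_bB_0$ maps isomorphically onto $S_d/\End(V)\cdot F$. The point $b$ is still generic on $B_0$ over its field of definition. Translating by $GL(V)$, we get a family $(\mathcal Y,\mathcal D)$ of log-manifolds over $GL(V)\times B_0$, with equivariant maps
$$x:\mathcal Y\to\bP^n,\qquad F:\mathcal Y\to S_d,\qquad\psi:\mathcal Y\dashrightarrow\mathrm{Grass}(S_e).$$
Its fiber over $(1,b)$ is $\tY$, and its base is \'etale over $S_d$ at this point. At a general point of $\tY$, the differentials of $\psi$ and of $(x,\psi)$ have their generic ranks.

Set $\cT=T_{\mathcal Y}(-\log\mathcal D)|_{\tY}$. The differential $\dot F$ of $F$ gives an exact sequence
$$0\to T_{\tY}(-\log D)\to\cT\xrightarrow{\ \dot F\ }S_d\to0,$$
and a similar one for the ordinary tangent bundles. Let $\tilde x$ be a local lift of $x$ to $V\setminus\{0\}$. The formula
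$$\theta(\xi)=\xi(\tilde x)-\frac1d\,\frac{\xi\bigl(F(\tilde x)\bigr)}{F(\tilde x)}\,\tilde x$$
is regular for logarithmic $\xi$ and linear under rescaling of $\tilde x$. It defines a map $\theta:\cT\to V\otimes H$ lifting $dx$. The vector field induced by $u\in\End(V)$ is sent to $u\tilde x$, so $\theta$ is surjective. It is injective on $T_{\tY}(-\log D)$, because $\nu$ is birational onto $Y$. Hence $\dot F$ is injective on $T=\ker\theta$.

By Euler's formula, the derivative of the polynomial $F$ at $\tilde x$ in the direction $\theta(\xi)$ equals $-\dot F(\xi)(\tilde x)$. So $\dot F$ identifies $T$ with a subsheaf of $M_d$. Moreover
$$S_d/T\simeq\cT/\bigl(T+T_{\tY}(-\log D)\bigr)\simeq(V\otimes H)/T_{\tY}(-\log D),$$
which proves (a).

Consider now $d\psi:T_{\mathcal Y}|_{\tY}\to\Hom(I,A)$. Let $\cK$ be its image, and put
$$T'=T\cap\ker d\psi,\qquad T''=\dot F(\ker d\psi),\qquad t=\rk dx(\ker d\psi).$$
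By generic smoothness, $t$ is the dimension of the general fiber of the image of $(x,\psi)$ over the Grassmannian. The fiber over a space of forms lies in the zero locus of these forms, so its Hilbert function in degree $e$ is at most $\rk A$. This gives $\binom{t+e}e\leq\rk A$.

The sheaf $\theta(\cT\cap\ker d\psi)\simeq(\cT\cap\ker d\psi)/T'$ has rank at most $t+1$. This gives the first assertion of (c). The second holds because both sides are the quotient of $T_{\mathcal Y}|_{\tY}$ by $T_{\tY}+\ker d\psi$.

Differentiating the identity $G(\tilde x)=0$, for $G$ a local section of $I$, shows that the composite $T_{\mathcal Y}|_{\tY}\to\Hom(I,H^e)$ factors through $dx$. This proves (d), and shows that $T/T'\simeq d\psi(T)$ lies in $\Hom(I,Q)$. Computing in two ways the degree of the image of $(d\psi,\theta)$ on $\cT$, we find
$$\deg d\psi(T)+n+1=\deg d\psi(\cT)+\deg\theta(\cT\cap\ker d\psi)\leq\deg\cK+t+1.$$
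Here we used that $d\psi(\cT)\subset\cK$ have the same rank, and that $V\otimes H$ is semistable of slope $1$.

Finally let $e=1$. The subsheaf $M_1\otimes V$ of $\End(V)\otimes\cO$ kills $\tilde x$, so it maps into $T$. Up to sign, $d\psi$ restricts on it to the natural surjection $M_1\otimes V\to Q\otimes I^*$. This completes (b).
\end{proof}

\subsection{Multiplying by moving forms}
Fix $e\geq1$. For $s>0$, let $I(s)\subset M_e$ be the step of the Harder--Narasimhan filtration which collects the slopes $\geq-s$. Thus all the slopes of $Q(s)=M_e/I(s)$ are $<-s$. Put $A(s)=S_e/I(s)$ and
$$\rho(s)=\rk A(s),\qquad h(s)=\deg A(s),\qquad w(s)=\mu_{\max}(A(s)).$$
Since $\deg Q(s)=h(s)-e$ and $A(s)$ is globally generated, we have
\begin{equation}\label{basic}
\rho(s)\leq1+e/s,\qquad0\leq h(s)\leq\rho(s)\,w(s).
\end{equation}
The slopes of $I(s)$ are non-positive and its degree is $-h(s)$. So it also has slopes $\geq-h(s)$.

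We call {\it $s$-quotient} a quotient $E$ of $S_d$ by a subsheaf of $M_d$ which contains $I(s)\cdot S_{d-e}$. It maps onto $H^d$. Its {\it defect} is $\delta(E)=d-\deg E$, and $\delta(E)\leq d$.

\begin{lemma}\label{mult}
Suppose $w=w(s)>0$. Let $E$ be an $s$-quotient and let $j$ be an integer with $1\leq j\leq d/e$. There are subsheaves $E_j^0\subset E_j\subset E$ such that:
\begin{enumerate}
\item[(a)] $E_j$ has slopes $\geq jw$;
\item[(b)] $E_j^0$ has slopes $\geq jw-\mu$ and maps to zero in $H^d$;
\item[(c)] $E_j/E_j^0$ has positive rank and slopes $\geq d-je$.
\end{enumerate}
In particular
\begin{equation}\label{defect}
\delta(E)\leq je+(\mu-jw)\rk E_j^0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $W\subset A(s)$ be a semistable subsheaf of slope $w$. It is not contained in $Q(s)$, so its image in $H^e$ is non-zero. Multiplication of forms gives a well-defined map $W^{\otimes j}\otimes S_{d-je}\to E$, whose composite with $E\to H^d$ is non-zero. Let $E_j$ be its image, and let $E_j^0$ be the image of $W^{\otimes j}\otimes M_{d-je}$. Then $E_j/E_j^0$ is a quotient of $W^{\otimes j}\otimes H^{d-je}$, and (a), (b), (c) follow. As $E/E_j$ is globally generated,
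$$\deg E\geq\deg E_j\geq d-je+(jw-\mu)\rk E_j^0 .\qedhere$$
\end{proof}

\subsection{Proof of Proposition \ref{key}}
Suppose that, for some $\varepsilon$, there is a sequence of counterexamples with $n\to\infty$. All asymptotic notation refers to this sequence. By (i) and Lemma \ref{var}(a), the quotient $N$ of $M_d$ has rank less than $n$ and degree at most $-\varepsilon$. Hence
$$\varepsilon/n\leq\mu\leq1 .$$
After passing to a subsequence, we are in one of two cases.

{\it Case 1: $n\mu\to\infty$.} Put $s_0=\mu/4$ and $a=4$.

{\it Case 2: $n\mu$ is bounded.} Put $s_0=3\varepsilon/(4n)$, and fix an integer $a\geq4$ such that $\mu\leq as_0$ along the sequence.

In both cases $a$ and $e=50a$ are constant, and for large $n$ we have
\begin{equation}\label{szero}
\frac1\mu\leq\frac1{s_0}\leq\min\Bigl\{\frac a\mu,\ \frac{4n}{3\varepsilon}\Bigr\}.
\end{equation}

\medskip\noindent{\bf Step 1.} {\it We have $w(s_0)=o(\mu)$.}

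\smallskip
We may assume that $w=w(s_0)$ is positive.

In Case 1, let $U$ be the last Harder--Narasimhan quotient of $M_1$. It has slope $-\mu$ and some rank $r\geq1$. Apply Lemma \ref{var} in degree $1$ to the kernel $I$ of $M_1\to U$. Then $T/T'=\Hom(I,U)$ has rank $r(n-r)$ and degree $r-nr\mu$. So $M_d/T'$ has rank at most $2rn$ and degree at most $r-nr\mu$. The image of $I(s_0)\cdot S_{d-e}$ in $M_d/T'$ has slopes $\geq-s_0$, hence degree at least $-2rns_0$. Dividing $S_d/T'$ by this image, we get an $s_0$-quotient $E$ with
$$\delta(E)\geq nr\mu-r-2rns_0=r(n\mu/2-1)\longrightarrow\infty .$$
Let $j$ be the largest integer with $je<\delta(E)$. Then \eqref{defect} forces $jw<\mu$, and $j\to\infty$.

In Case 2, let $\overline N$ be the quotient of $N$ by its torsion and by the part of its Harder--Narasimhan filtration with slopes $\geq-s_0$. Then $\deg\overline N\leq-\varepsilon+ns_0=-\varepsilon/4$. So the rank $q<n$ of $\overline N$ satisfies $q\geq\varepsilon/(4\mu)\to\infty$. Let $E$ be the corresponding quotient of $S_d/T$, which is an extension of $H^d$ by $\overline N$. All slopes of $\overline N$ are $<-s_0$, so $E$ is an $s_0$-quotient. Moreover $\deg E<d$.

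Take $j=\lfloor q/e\rfloor$ and suppose $jw\geq\mu$. Then $E_j^0\subset\overline N$ has slopes $\geq0$, so it vanishes, and $E_j$ has slopes $\geq d-je\geq1$. The sheaf $E/E_j$ has slopes $\geq1$, because it is a quotient of $V\otimes H$. Since $\rk E=q+1$ and $\rk E_j\geq1$, we get $\deg E\geq d-je+q\geq d$, a contradiction. So again $jw<\mu$ with $j\to\infty$.

\medskip\noindent{\bf Step 2.} {\it Let $s$ be $s_0$ or $s_0/10$, and let $s'=s/10$. If $w(s)=o(\mu)$, then}
\begin{equation}\label{contract}
w(s')=O\Bigl(\frac{w(s)}n+\frac{\tau\mu}{n^2}\Bigr).
\end{equation}

Write $I,Q,\rho,h,w$ for the objects attached to $s$, and $I',h',w'$ for those attached to $s'$. We may assume $w'>0$. By \eqref{basic} and \eqref{szero},
$$\rho=O(1/\mu)=O(n),\qquad h=O(w/\mu)=o(1),\qquad h'=O(w'/\mu).$$
Apply Lemma \ref{var} to $I$. Since $e\geq2$, we have $t+1=O(\mu^{-1/2})=O(\sqrt n)$.

We first bound $\cK$. By Lemma \ref{var}(c) and (ii),
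\begin{equation}\label{height}
0\leq\deg(S_d/T'')\leq\deg\cK+\tau .
\end{equation}
Let $\cK_0=\cK\cap\Hom(I,Q)$. By Lemma \ref{var}(d), $\cK/\cK_0$ is a subsheaf of $\Hom(I,H^e)$ of rank at most $n$. Applying \eqref{hom} to both pieces gives
$$-\tau\leq\deg\cK\leq(-s\rk\cK_0+h\rho)+(en+h).$$
Thus $\rk\cK=O(n/\mu)$. Using \eqref{hom} once more,
\begin{equation}\label{degK}
\deg\cK\leq w\rk\cK+h\rho=O(nw/\mu)=o(n).
\end{equation}

Next we bound the image $R$ of $I'\cdot S_{d-e}$ in $M_d/T'$. Put $R_0=R\cap(T/T')$. The sheaf $R/R_0$ embeds in $N$, and the cokernel has slopes $\geq-\mu$. So $R/R_0$ has rank at most $n$ and degree at most $\mu n$. By Lemma \ref{var}(b) and \eqref{hom}, $\deg R_0\leq-s\rk R_0+h\rho$. On the other hand $R$ has slopes $\geq-s'$. Therefore
$$(s-s')\rk R_0\leq h\rho+\mu n+s'n .$$
Since $\rk R\leq n+\rk R_0$, $\mu\leq1$ and $s'\leq1/10$, this yields
\begin{equation}\label{rankR}
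\rk R=o(n^2),\qquad s'\rk R\leq n/4+o(n).
\end{equation}

Now let $E$ be the quotient of $S_d/T'$ by $R$. It is an $s'$-quotient. By Lemma \ref{var}(b), \eqref{degK} and \eqref{rankR}, for large $n$ we have
\begin{align*}
\delta(E)&=-\deg N-\deg(T/T')+\deg R\\
&\geq n-t-\deg\cK-s'\rk R\ \geq\ n/2 .
\end{align*}
Take $j=\lfloor n/(4e)\rfloor$ in Lemma \ref{mult}. Then \eqref{defect} gives $\rk E_j\geq n/(4\mu)$.

Let $E'$ be the quotient of $S_d$ by $T''+I'\cdot S_{d-e}$. By Lemma \ref{var}(c), the surjection $E\to E'$ has a kernel of rank at most $t+1$. So for large $n$ the image of $E_j$ in $E'$ has rank at least $n/(5\mu)$. This image has slopes $\geq jw'$, and its cokernel is globally generated. Hence
$$\deg E'\geq\frac{jn}{5\mu}\,w'.$$
On the other hand, the kernel of $S_d/T''\to E'$ has rank at most $\rk R$ and slopes $\geq-h'$. So \eqref{height}, \eqref{degK} and \eqref{rankR} give
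$$\deg E'\leq\deg\cK+\tau+h'\rk R\leq O(nw/\mu)+\tau+o(n^2)\,w'/\mu .$$
Since $j\sim n/(4e)$, the last term is absorbed by the lower bound, and \eqref{contract} follows.

\medskip\noindent{\bf Step 3.} {\it Conclusion.}

\smallskip
Put $s_1=s_0/10$ and $s_2=s_0/100$. Steps 1 and 2 give $w(s_1)=o(\mu/n)$, so $h(s_1)=o(1/n)$. For large $n$ this is less than $s_2$. Then $I(s_1)$ has slopes $\geq-s_2$, which means that $I(s_1)=I(s_2)$. A second application of Step 2 gives
$$w(s_1)=w(s_2)=O\Bigl(\frac{w(s_1)}n+\frac{\tau\mu}{n^2}\Bigr).$$
Hence $w(s_1)=O(\tau\mu/n^2)$ and $h(s_1)=O(\tau/n^2)$. In particular $h(s_1)\leq\tau$ for large $n$, including when $\tau=0$.

Finally, $I(s_0)/I(s_1)$ has degree at least $-h(s_0)=-o(1)$ and all its slopes are $<-s_1$. For large $n$ its rank is therefore at most $1/s_0$. By \eqref{basic},
$$\rho(s_1)\leq1+(e+1)/s_0 .$$
In view of \eqref{szero}, the sheaf $I(s_1)$ satisfies the conclusion of the proposition for large $n$. This contradicts the choice of the sequence.\qed

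\section{The subvarieties which are not of log-general type}

\subsection{Curves of low degree}
Proposition \ref{key} will reduce everything to curves of low degree, for which a count of parameters suffices. Put
$$p(m,r)=\sum_{j\geq1}\max\{0,\ m-1-j(r-1)\},$$
so that $p(m,m)=0$.

\begin{lemma}\label{count}
Let $X$ be very general. The rational curves $C\not\subset X$ of degree $m$ which span a $\bP^r$ and satisfy $i(C,X)\leq2$ form a family of dimension at most
$$n-1-m(d-n-1)-(m-r)(n-r)+p(m,r).$$
There are none if this number is negative. In particular, the bicontact curves of degree $m$ sweep out a locus of dimension at most $n-m(d-n-1)$.
\end{lemma}

\begin{proof}
Such a curve has a parametrization $f$ by binary forms of degree $m$ with $F\circ f=u^iv^{dm-i}$ for some $i$. The coefficients of $f$ form a matrix of rank $r+1$, so $f$ depends on $(n+1)(m+1)-(m-r)(n-r)$ parameters. By \eqref{cast}, for given $f$ the equation imposes at least $dm+1-p(m,r)$ independent conditions on $F$. The set of pairs $(f,F)$ is defined over $\bQ$. So its fiber over our $F$ has dimension at most the difference of these two numbers. It remains to subtract $1$ for the torus of reparametrizations preserving $u^iv^{dm-i}$.
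\end{proof}

\subsection{Proofs of Theorems \ref{t1} and \ref{t3}}

\begin{proof}[Proof of Theorem \ref{t3}]
Suppose that $C$ has genus at most $1$ and violates the inequality. Take $\alpha=[\widetilde C]/\deg C$. Since $\deg T_{\widetilde C}\geq0$, Proposition \ref{key} applies with $\tau=0$. The subsheaf $I\subset S_e$ which it provides has degree zero. It is therefore a constant space of forms, and these forms vanish on $C$. If $C$ spans a $\bP^r$, then \eqref{span} gives
\begin{equation}\label{final}
h_C(e)\leq1+(e+1)b,\qquad b=\min\{ar,\ 4n/(3\varepsilon)\}.
\end{equation}
We may assume $n\geq\varepsilon$, so that $b\geq1$. By Lemma \ref{hilb}, $\deg C\leq1.1\,b<3n/(2\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Suppose that $Y$ is swept out by bicontact curves. These form a bounded family, so one irreducible family, of some degree $m$, sweeps out $Y$. By Lemma \ref{count}, $k\leq n-m(d-n-1)$. Moreover, there is a dominant generically finite morphism $\bC^*\times B\to Y\setminus X$ for some variety $B$. Hence $Y$ is not of log-general type \cite[Ch.~11]{Ii}.

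We prove the converse by induction on $k$. Assume that $Y$ is not of log-general type. Consider a non-constant rational map $\psi$ on $\tY$ with positive-dimensional fibers, resolved on a higher log-resolution. Look at the components of its smooth fibers which are not of log-general type. If they have dense union, the induction hypothesis applies to them and we are done. So we may assume that, for every such $\psi$, the components of the very general fiber are of log-general type.

As $\overline K_{\tY}$ is not big, there is a normalized movable class with $\overline K_{\tY}\cdot\alpha\leq0$. Thus condition (i) of Proposition \ref{key} holds with $\varepsilon=1$. Let us check (ii) with $\tau=0$. Let $\psi$ be non-constant, and let $\mathcal F$ be the kernel of $d\psi$ on $T_{\tY}(-\log D)$. Apply Theorem \ref{CP} to a smooth model of the Stein factorization of $\psi$, and push forward to $\tY$. We get $\deg\mathcal F\leq0$, whence
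$$\deg d\psi(T_{\tY})\geq\deg d\psi\bigl(T_{\tY}(-\log D)\bigr)=-\overline K_{\tY}\cdot\alpha-\deg\mathcal F\geq0 .$$

Proposition \ref{key} now provides $I\subset M_e$ of degree zero. We claim that the associated map $\psi$ is constant. Otherwise, the log-canonical divisor of a log-resolution on which $\psi$ is defined is big relative to $\psi$. It becomes big after adding a large multiple of the Pl\"ucker class. Pushing forward, $\overline K_{\tY}+l\,c_1(S_e/I)$ is big for large $l$. This is impossible, since its degree is not positive.

So $I$ is a fixed space of forms vanishing on $Y$, and \eqref{final} holds for $Y$ with $\varepsilon=1$. By Lemma \ref{hilb}, $Y$ is a curve. Its degree $m$ and the dimension $r$ of its span satisfy
$$m\leq3n/2,\qquad m\leq1.1\,r\sqrt n .$$
Since $Y$ meets $X$ and $\chi(Y)\leq0$, it is rational and $i(Y,X)\leq2$.

It remains to see that $\beta=m-r$ is zero. As $d\geq n+2$, Lemma \ref{count} gives
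$$p(m,r)\geq\beta+1+(\beta-1)(n-r).$$
If $1\leq\beta\leq r-1$, then $p(m,r)=\beta$, a contradiction. If $\beta\geq r$, then $2\leq r\leq m/2\leq3n/4$, so the right-hand side exceeds $\beta n/8$. But
$$p(m,r)\leq\beta\,\frac{m-1}{r-1}\leq2.2\,\beta\sqrt n,$$
which is a contradiction for large $n$. Hence $Y$ is a bicontact curve.
\end{proof}

Corollary \ref{cor} follows at once from Theorem \ref{t1} and Lemma \ref{count}. The next example shows that every degree allowed by Lemma \ref{count} occurs.

\begin{example}\label{example}
Suppose that $m(d-n-1)\leq n-1$. Let $f:\bP^1\to\bP^n$ parametrize a rational normal curve $\Gamma$ of degree $m$. Its normal bundle sits in an exact sequence on $\bP^1$,
$$0\to\cO(1)^2\to V\otimes\cO(m)\to N_\Gamma=\cO(m+2)^{m-1}\oplus\cO(m)^{n-m}\to0 .$$
Our assumption says that $h^0(N_\Gamma)\geq dm-2$. Using monomials, we can therefore find $\varphi:N_\Gamma\to\cO(dm)$ whose image on global sections contains $u^iv^{dm-i}$ for $3\leq i\leq dm$.

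The quadrics through $\Gamma$ generate $N_\Gamma^*(2m)$. The kernel of the evaluation map has degree at least $-nm$ and non-positive summands, so its twist by $\cO((d-2)m)$ has no $H^1$. Hence $\varphi$ is the normal derivative of a form $G\in S_d$ vanishing on $\Gamma$.

Choose $F_0$ with $F_0\circ f=uv^{dm-1}$, and put $F=F_0+\lambda G$ with $\lambda$ general. The derivative at $f$ of the map $f'\mapsto F\circ f'$ is surjective. Indeed, $H^0(\cO(1)^2)$ accounts for the monomials with $i\leq2$, and $\varphi$ accounts for the others. By the implicit function theorem, every hypersurface near $\{F=0\}$ has a bicontact curve of degree $m$. As this condition is constructible, the general hypersurface has one too.
\end{example}

\section{Algebraic hyperbolicity outside $Z(X)$}

We need an inequality of Arakelov type. Fix a stable type of pointed curves and an ample line bundle $L$ on the corresponding moduli space of stable curves with unordered marked points. There is a constant $c_0$ with the following property. Let $C$ be a smooth projective curve and $\Sigma\subset C$ a finite set with $2g(C)-2+\#\Sigma>0$. Then the classifying map of any family of smooth pointed curves of this type over $C\setminus\Sigma$ satisfies
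\begin{equation}\label{arakelov}
L\cdot C\leq c_0\,\bigl(2g(C)-2+\#\Sigma\bigr).
\end{equation}
This is the Ahlfors--Schwarz lemma for the Weil--Petersson metric. That metric has holomorphic sectional curvature bounded above by a negative constant, and its K\"ahler form represents a multiple of the ample class $\kappa_1$; see \cite{W}.

\begin{proof}[Proof of Theorem \ref{t2}]
By Theorem \ref{t1}, every curve not contained in $X\cup Z(X)$ has $\chi\geq1$. Suppose that the theorem fails. Then there is a sequence of such curves $C_i$, of degrees $m_i$, with $\tau_i=\chi(C_i)/m_i\to0$. Here $n$, $d$ and $X$ are fixed.

For large $i$, Proposition \ref{key} applies to $C_i$ with $\varepsilon=1/2$ and $\tau=\tau_i$. Passing to a subsequence, we may assume that $a$, $e$ and $\rho=\rk(S_e/I)$ do not depend on $i$. We obtain maps from $\widetilde C_i$ to a fixed Grassmannian $\mathbb G$, of degree $o(m_i)$. Writing $\mu_i$ for the invariant $\mu$ of $C_i$, we have
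\begin{equation}\label{rho}
\rho\leq1+(e+1)a/\mu_i .
\end{equation}

Take a minimal closed subset of $\bP^n\times\mathbb G$ containing infinitely many of the lifted curves, and discard the other curves. This subset is irreducible, and each of its proper closed subsets contains only finitely many of the curves. Let $\pi:W\to B$ be a smooth projective model of the Stein factorization of its projection to $\mathbb G$. For large $i$, the curve $\widetilde C_i$ lifts to $W$ and has non-negative degree on any given effective divisor. The Pl\"ucker class is big on $B$. It follows that
\begin{equation}\label{small}
\pi^*\Delta\cdot\widetilde C_i=o(m_i)\qquad\text{for every divisor }\Delta\text{ on }B .
\end{equation}
These remarks apply to all higher models as well.

A general fiber of $\pi$ maps birationally onto a subvariety $\Gamma\subset\bP^n$ with $h_\Gamma(e)\leq\rho$. Let $r$ be the dimension of its span. We may assume that the span defines a morphism from $B$ to a Grassmannian. By \eqref{small}, the linear forms vanishing on the span give a subsheaf of $M_1$ on $\widetilde C_i$ of corank $r$ and normalized degree $o(1)$. Hence $r\geq1$ and $r\mu_i\geq1-o(1)$. By \eqref{rho}, $h_\Gamma(e)\leq1+(e+1)ar$. So $\Gamma$ is a curve, by Lemma \ref{hilb}.

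If $\chi(\Gamma)\leq0$, then $\Gamma$ is a bicontact curve by Theorem \ref{t1}. The image of $W$ in $\bP^n$ would then lie in $Z(X)$, which is excluded. So, over a dense open subset $B^\circ$, the fibers of $\pi$ with their points over $X$ form a family of smooth stable pointed curves.

Let $W^\circ$ be the complement of the preimage of $X$ in $\pi^{-1}(B^\circ)$. Marking one more point gives a family of pointed curves over $W^\circ$. After blowing up $W$, we may assume that its classifying map is a morphism on $W$. This map is non-constant on the general fiber of $\pi$, since a stable pointed curve has finitely many automorphisms. Hence $lL+\pi^*\Delta-H$ is big on $W$, for some $l>0$ and some ample divisor $\Delta$ on $B$.

By \eqref{small}, at most $i(C_i,X)+o(m_i)$ points of $\widetilde C_i$ map outside $W^\circ$. So \eqref{arakelov} gives $L\cdot\widetilde C_i=o(m_i)$. For large $i$ we conclude that
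$$m_i\leq(lL+\pi^*\Delta)\cdot\widetilde C_i=o(m_i),$$
which is absurd.
\end{proof}

\end{document}
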